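\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Acc}{\mathsf{Acc}}
\newcommand{\Rej}{\mathsf{Rej}}
\newcommand{\miss}{\mathsf{miss}}
\newcommand{\viol}{\mathsf{viol}}
\newcommand{\lin}{\mathsf{line}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}

\title{Planted Clique Is Hard for Monotone Combinations of\\ Semidefinite Programming and Linear Algebra}
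\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no monotone circuit of size $n^{o(\log n)}$ can certify that a random graph from $G(n,1/2)$ has no clique of size $n^{1/2-\eps}$, even if each gate may solve an arbitrary semidefinite program to accuracy $n^{-o(\log n)}$, or an arbitrary linear system over a field of its choice. The depth is unrestricted. The same circuits cannot detect a planted clique of that size if they have to tolerate the random deletion of a small constant fraction of the other edges. Both the exponent $1/2$ and the size $n^{\Omega(\log n)}$ are optimal. The Sum-of-Squares algorithm is a single gate in this model.

The proof rests on a \emph{planting lemma}: a semidefinite program or span program that accepts a well-spread family of cliques also accepts a random graph. This lemma takes the place of the sunflower lemma in Razborov's method of approximations.
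\end{abstract}

\tableofcontents

\section{Introduction}

In the \emph{planted clique} problem \cite{Jer92,Kuc95} we are given a graph from $G(n,1/2)$ to which a clique on $k$ random vertices may have been added. Exhaustive search notices the clique in time $n^{O(\log n)}$ once $k\ge 3\log n$, but polynomial-time algorithms are known only for $k=\Omega(\sqrt n)$ \cite{AKS98}. The conjecture that $k=n^{1/2-\eps}$ is hard underlies much of what we believe about the complexity of statistical inference.

The main evidence for it consists of lower bounds for restricted algorithms. Feige and Krauthgamer \cite{FK03} treated the Lov\'asz--Schrijver hierarchy, and Meka, Potechin and Wigderson \cite{MPW15} began the study of the stronger Sum-of-Squares (SoS) hierarchy. Barak, Hopkins, Kelner, Kothari, Moitra and Potechin \cite{BHKKMP} then showed that SoS needs degree $\Omega(\eps^2\log n)$ to rule out cliques of size $n^{1/2-\eps}$. Sharper bounds are now known at degrees two and four \cite{PX26,XFQT26}.

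A skeptic can raise three objections to this evidence. First, SoS is only one family of semidefinite programs (SDPs). Lee, Raghavendra and Steurer \cite{LRS15}, and recently Kothari and Lin \cite{KL26}, proved lower bounds for all small SDP relaxations, but for worst-case instances of other problems. Second, an algorithm need not solve just one program. It can use the answer to prune the graph, solve another program, and repeat. Third, SDPs are known to miss an efficient algorithm: random 3XOR is exponentially hard for SoS \cite{Gri01,Sch08} and is solved by Gaussian elimination.

We answer all three objections for algorithms that use the graph monotonically. Our model, defined in Section~\ref{sec:model}, is a monotone circuit whose gates are SDPs and span programs. We call it an \emph{SDP--span circuit}. The \emph{cost} of a gate bounds its dimension and, for an SDP, the inverse of its accuracy. Let $K_S$ be the graph consisting of a clique on $S$ and no other edges.

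\begin{theorem}[Main Theorem]\label{thm:main}
Fix $0<\eps<1/2$ and let $n$ be large enough in terms of $\eps$. Let $0<p\le 1/2$ and $k\le n^{1/2-\eps}$, and let $d$ be an integer with
\[
2\le d\le \frac{\eps^2\log n}{1000\log(2/p)} .
\]
Consider an SDP--span circuit with at most $n^{\eps d/2}$ gates, each of cost at most $n^d$. If it accepts $K_S$ for more than a $2n^{-\eps/2}$ fraction of the $k$-sets $S\subseteq[n]$, then it rejects $G(n,p)$ with probability at most $n^{-d}$.
\end{theorem}

A \emph{refutation} algorithm must accept every graph with a $k$-clique and reject most random graphs. Taking $p=1/2$ shows that refutation needs total cost $n^{\Omega(\log n)}$. The theorem also applies to \emph{detection}, provided that the algorithm is mildly robust.

\begin{corollary}[Robust detection]\label{cor:detect}
Let $0<\eta\le1/2$, and take $\eps,k,d$ and the circuit as in Theorem~\ref{thm:main} with $\eta$ in place of $p$. For a uniformly random $k$-set $S$,
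\[
\Pr[\text{it accepts } G(n,\tfrac12-\eta)\cup K_S]+\Pr[\text{it rejects } G(n,\tfrac12)]\le 1+2n^{-\eps/2}.
\]
\end{corollary}

The bound on the cost is $n^{\Omega(\log n)}$ for constant $\eta$, and is superpolynomial whenever $\eta=n^{-o(1)}$. For $k\ge C\sqrt n$, a single SDP tolerates arbitrary deletions outside the clique \cite{FK00}.

Lower bounds for clique against circuits of AND and OR gates go back to Razborov \cite{Raz85} and Alon and Boppana \cite{AB87}. The versions closest to ours are those of Rossman \cite{Ros14} and of B{\l}asiok and Meierh\"ofer \cite{BM25}, who compare $K_S$ with a random graph. That model is too weak to see the $\sqrt n$ threshold, and indeed it cannot simulate SDPs \cite{Tar88}. Worst-case lower bounds for a single monotone span program appear in \cite{BGW99,PR18}. Monotone circuits with linear programming gates were introduced by Oliveira and Pudl\'ak \cite{OP19}, and Sheshadri's recent lower bounds for Lov\'asz--Schrijver proofs \cite{She26} also involve a worst-case circuit lower bound. We know of no earlier planted clique lower bound for general span programs or for compositions of general SDPs.

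\begin{remark}[What is not proved]
Theorem~\ref{thm:main} is unconditional, but it does not prove the planted clique conjecture. Negations are not allowed, and Corollary~\ref{cor:detect} says nothing about $\eta=0$. The SDPs may have arbitrary real coefficients, but they are solved to accuracy $n^{-d}$ and not exactly. Lattice reduction is not one of our gates. We also keep $\eps$ fixed, whereas \cite{BHKKMP} allow it to tend to zero.
\end{remark}

\section{Planted Clique and Monotone Inference}\label{sec:model}

Think of each wire as saying that some partial solution has not yet been ruled out. Adding edges to the graph can only keep more partial solutions alive, so it is natural for such reasoning to be monotone.

\subsection{Gates and Circuits}

A \emph{gate} with $t$ inputs is a pair of disjoint sets $\Acc,\Rej\subseteq\{0,1\}^t$, with $\Acc$ closed upward and $\Rej$ closed downward. It outputs $1$ on $\Acc$ and $0$ on $\Rej$. On other inputs it may output either bit.

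\begin{definition}[Semidefinite gate]
Let $t\le r$ and $\theta\ge 0$. Let $P\subseteq[0,1]^t$ be a nonempty compact set that is an affine image of an affine slice of the cone of $r\times r$ positive semidefinite (PSD) matrices. Put
\[
\viol(z)=\min_{x\in P}\ \sum_{i:\,z_i=0}x_i,\qquad
\Acc=\{\viol\le\theta\},\qquad \Rej=\{\viol\ge\theta+1/r\}.
\]
This is a \emph{semidefinite gate of cost $r$}. So is its \emph{dual}, which accepts $z$ when $\mathbf 1-z\in\Rej$ and rejects $z$ when $\mathbf 1-z\in\Acc$.
\end{definition}

\begin{definition}[Span gate \cite{KW93}]
A \emph{span gate of cost $r$} consists of a target vector and at most $r$ further vectors over some field, each of the latter labeled by an input. It accepts $z$ if the target is spanned by the vectors whose inputs are $1$. Otherwise it rejects $z$.
\end{definition}

An \emph{SDP--span circuit} is an acyclic network of such gates with one output gate. Its inputs are the edge indicators of a graph on $[n]$ and the constants $0$ and $1$. Different gates may use different fields. The circuit \emph{accepts} a graph if it outputs $1$ for every permitted behavior of its gates, and \emph{rejects} the graph if it outputs $0$ for every such behavior.

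\subsection{What the Model Contains}

AND and OR are span gates, so the model contains all monotone dynamic programming, pruning and branching. A span gate can test whether a linear system is solvable using only the variables that are still alive. This covers Nullstellensatz and affine relaxations over any field.

For SoS of degree $d'\ge4$, let $P$ consist of the vectors $(\tilde{\mathbb E}\,x_ux_v)_{u<v}$, where $\tilde{\mathbb E}$ ranges over degree-$d'$ pseudo-expectations on $\{0,1\}^n$ with $\tilde{\mathbb E}\sum_v x_v\ge k$. With $\theta=0$ this is a gate of cost $n^{O(d')}$. So for fixed $\eps$, the theorem of \cite{BHKKMP}, with the clique constraints enforced to accuracy $n^{-d}$, is a one-gate case of Theorem~\ref{thm:main}.

These tools can be interleaved freely. For example, a circuit can delete every edge whose common neighborhood is refuted by SoS, by a relaxation modulo $2$, or by one modulo $3$, and repeat until nothing changes.

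\begin{remark}[Tightness]
An OR over all cliques of size $\lceil3\log n\rceil$ refutes with $n^{O(\log n)}$ gates. For $k\ge3\sqrt n$ one gate of polynomial cost is enough. Let $P$ contain those $x$ for which some $Y\succeq0$ has $\tr Y=1$, $\sum_{u,v}Y_{uv}\ge k$ and $|Y_{uv}|\le x_{uv}$ for $u\ne v$. Then $\viol(K_S)=0$. On the other hand $k\le1+\|A\|+4\,\viol(G)$, where $A$ is the $\pm1$ adjacency matrix of $G$, and $\|A\|=(2+o(1))\sqrt n$ for $G\sim G(n,1/2)$.
\end{remark}

\section{Proving the Lower Bound: A Technical Overview}

Following Razborov, we replace each wire by an OR of small clique indicators. A small set $C$ becomes a term if adding $K_C$ to a random graph almost surely stops the gate from rejecting. This rule makes few errors on random graphs. If it made many errors on cliques, the erroneous cliques would contain a family that is well spread outside a small common core. The planting lemma says that this core is a term, which is a contradiction. We prove the lemma separately for the two kinds of gate.

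\paragraph{Semidefinite gates.}
A gate that separates the two kinds of input gives a matrix of small PSD rank. We test this matrix against the pseudo-calibrated density of \cite{BHKKMP}. The difficulty is positivity, since the factors are arbitrary functions of the graph. Kothari and Lin \cite{KL26} discovered that noise turns any PSD-valued function into a sum of squares of nearly low-degree functions. We adapt their argument to noise that only adds edges, because such noise preserves the clique constraints. A low-degree function sees few vertices of a spread clique, and on such functions pseudo-calibration agrees with true planting.

\paragraph{Span gates.}
Over an arbitrary field there is no useful notion of a small error, so we count dimensions, as in \cite{Raz90,PR18}. The lifting theorem of \cite{PR18} concerns Boolean variables and all inputs. We need large alphabets, and we have only a sparse set of cliques and a sparse set of graphs. We give each vertex a label and build a gadget from words with one hole. The gadget makes every violated constraint lie in a small space. Standard monomials and the spread lemma then show that the rank stays large on our sparse sets.

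\section{Preliminaries}

Logarithms are in base $2$. For a matrix, $\|\cdot\|_{\rm op}$, $\|\cdot\|_F$ and $\|\cdot\|_{\rm tr}$ are the operator, Frobenius and trace norms. For a matrix-valued function of a random graph, $\|F\|^2=\E\|F(G)\|_F^2$.

A matrix $W$ has \emph{PSD rank} at most $R$ if $W(a,b)=\tr(A(a)B(b))$ for $R\times R$ PSD matrices $A(a),B(b)$. PSD rank is subadditive, and a nonnegative matrix of rank one has PSD rank one.

\begin{fact}[Factorization and rescaling]\label{fact:psd}
(a) \cite{GPT13} Let $P$ be an affine image of an affine slice of the $r\times r$ PSD cone. If $x^a$ are points of $P$ and $\phi_b$ are affine functions that are nonnegative on $P$, then $(\phi_b(x^a))_{a,b}$ has PSD rank at most $r+1$.

(b) \cite[Cor.~6.8]{FGPRT15} A finite matrix of PSD rank at most $R$ with entries at most $r$ has a factorization of size $R$ with $\|A(a)\|_{\rm op}\le1$ and $\|B(b)\|_{\rm op}\le Rr$.
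\end{fact}

\begin{fact}[Hypercontractivity {\cite[Thm.~10.21]{OD14}}]\label{fact:hyper}
If $f$ is a multilinear polynomial of degree $a$ in independent variables whose atoms have probability at least $1/3$, then $\|f\|_s\le(3s)^{a/2}\|f\|_2$ for $s\ge2$.
\end{fact}

A family of sets is \emph{$\xi$-spread} if a uniformly random member contains each set $T$ with probability at most $\xi^{|T|}$.

\begin{fact}[Spread lemma \cite{ALWZ21,Bel23}]\label{fact:spread}
There is an absolute constant $c_0$ with the following property. Take a $\xi$-spread family of sets of size at most $k$, where $k\ge2$, and let $0<\delta\le1/2$. Select each element independently with probability at least $c_0\xi\log(k/\delta)$. With probability at least $1-\delta$, all elements of some member are selected.
\end{fact}

\section{The Approximator}

\begin{center}\fbox{\begin{minipage}{0.95\textwidth}
\textbf{Important Parameters.}
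Accepted graphs are closed upward, so we may assume $k=\lfloor n^{1/2-\eps}\rfloor$. We set
\[
w=\lfloor\sqrt n\rfloor,\quad M=\lfloor n^{\eps}\rfloor,\quad m=wM,\quad \Lambda=n^{\eps/2},\quad \sigma=\Lambda/m,\quad D=\lceil 24d/\eps\rceil .
\]
Then $km\le n$, $d\le D\le\log n$, and
\begin{equation}\label{eq:par}
k\sigma\le2n^{-3\eps/2},\qquad (2/p)^D\le n^{\eps/40},\qquad \Lambda^{-D}\le n^{-12d}.
\end{equation}
\end{minipage}}\end{center}

A uniform $k$-set can be sampled by choosing $k$ disjoint random \emph{parts} of size $m$ and then one vertex from each. By averaging, we fix the parts so that the circuit accepts $K_y$ for more than a $2/\Lambda$ fraction of the $m^k$ \emph{transversals} $y$.

A \emph{small set} is a subset of a transversal of size at most $d$. There are at most $n^d$ of them. A \emph{DNF} is a graph function of the form ``one of these small sets is a clique'', and those sets are its \emph{terms}. We replace any singleton term by $\emptyset$, which does not change the function. Thus a DNF is $1$ on $K_y$ exactly when $y$ contains one of its terms.

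\subsection{The Planting Lemma}

\begin{lemma}[Planting Lemma]\label{lem:plant}
Let $(\Acc,\Rej)$ be a semidefinite or span gate of cost $r\le n^d$, and let $z=(z_1,\dots,z_t)$ be DNFs. Let $C_0$ be a small set, and let $\cY$ be a family of transversals containing $C_0$. Suppose that
\begin{enumerate}
\item $z(K_y)\in\Acc$ for all $y\in\cY$;
\item the family $\{y\setminus C_0:y\in\cY\}$ is $\sigma$-spread;
\item $|\cY|\ge n^{-d}m^{k-|C_0|}$.
\end{enumerate}
Then $\Pr_{G\sim G(n,p)}[z(G\cup K_{C_0})\in\Rej]\le n^{-3d}$.
\end{lemma}

\subsection{Proof of Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first record how to find a core. Let $\mathcal F$ be a family of transversals of density $\delta>\Lambda^{-d-1}$. Choose an inclusion-maximal $C_0$ with $\Pr_{y\in\mathcal F}[C_0\subseteq y]\ge\sigma^{|C_0|}$. This probability is at most $m^{-|C_0|}/\delta$, so $\Lambda^{|C_0|}\le1/\delta$. Hence $|C_0|\le d$, and $C_0=\emptyset$ if $\delta>1/\Lambda$. The family $\cY=\{y\in\mathcal F:C_0\subseteq y\}$ satisfies condition 2 by maximality. It satisfies condition 3 because $|\cY|\ge\delta m^k\sigma^{|C_0|}$ and $\Lambda^{d+1}\le n^d$.

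Now assign a DNF to each wire, in topological order. Constants and edges that are small sets represent themselves. Other edges never occur in any $K_y$, and get the DNF $0$. For a gate $g$ whose inputs have DNFs $z$, let $\tilde g$ have as terms all small sets $C$ with
\[
\Pr_G[z(G\cup K_C)\in\Rej]\le n^{-3d}.
\]

Call $G$ an \emph{error at $g$} if $\tilde g(G)=1$ and $z(G)\in\Rej$. In that case $G=G\cup K_C$ for some term $C$. So $G\sim G(n,p)$ is an error at $g$ with probability at most $n^d\cdot n^{-3d}$.

Call $y$ an \emph{error at $g$} if $\tilde g(K_y)=0$ and $z(K_y)\in\Acc$. These errors have density at most $\Lambda^{-d-1}$. Otherwise their core $C_0$ would be a term by Lemma~\ref{lem:plant}, although it lies inside an error.

There are at most $\Lambda^d$ gates. So at most a $1/\Lambda$ fraction of transversals, and an $n^{-d}$ fraction of graphs, are errors anywhere. Let the \emph{low run} of the circuit be the one in which gates output $1$ only on $\Acc$, and the \emph{high run} the one in which they output $0$ only on $\Rej$. By induction over the gates, if $y$ is not an error then each DNF is at least the value of its wire in the low run on $K_y$. If $G$ is not an error then each DNF is at most the value of its wire in the high run on $G$.

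At the output gate we therefore have $z(K_y)\in\Acc$ for more than a $1/\Lambda$ fraction of the transversals. This family has empty core, so $\emptyset$ is a term and the output DNF is identically $1$. Thus the high run outputs $1$ on every $G$ that is not an error, and no such $G$ is rejected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:detect}]
Let $p=\eta/(\frac12+\eta)\in[\eta,\frac12]$. Then $G(n,\frac12)$ is the union of independent graphs $G_0\sim G(n,\frac12-\eta)$ and $G\sim G(n,p)$. Fix $G_0$ and replace its edges by the constant $1$. By Theorem~\ref{thm:main}, one of the two conditional probabilities is at most $2n^{-\eps/2}$. Now average over $G_0$.
\end{proof}

\subsection{Proof Plan}

The rest of the paper proves Lemma~\ref{lem:plant}. Let $\cR=\{G:z(G\cup K_{C_0})\in\Rej\}$, and assume for a contradiction that
\[
\beta=\Pr_{G\sim G(n,p)}[G\in\cR]>n^{-3d}.
\]
From now on $y$ is uniform in $\cY$. Let $\miss_C(G)$ be $1$ if $C$ is not a clique in $G\cup K_{C_0}$, and $0$ otherwise. Whenever $z_i(K_y)=1$, fix a term $C_i(y)\subseteq y$ of $z_i$.

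\section{Planting for Semidefinite Gates}

\subsection{Factorization}

Let $\gamma_C(y)\le r$ be the number of inputs $i$ with $C_i(y)=C$. The next lemma uses a matrix of the kind studied by Hrube\v{s} \cite{Hru20}. Its routine proof is in Appendix~\ref{app:factor}.

\begin{lemma}\label{lem:factor}
There are PSD matrices $A(G),B(y)$ of order $R\le n^{3d}$, with $\|A(G)\|_{\rm op}\le1$ and $\|B(y)\|_{\rm op}\le n^{4d}$, such that for all graphs $G$ and all $y\in\cY$,
\begin{equation}\label{eq:factor}
\tr(A(G)B(y))=\mathbf 1_{\cR}(G)\Big(\sum_C\gamma_C(y)\,\miss_C(G)-\frac1r\Big).
\end{equation}
\end{lemma}

Let $\pi=p/2$, and write $G(n,p)=G\cup\Gamma$ with $G\sim G(n,\pi)$ and $\Gamma$ an independent random graph. For a graph function $f$ put $\bar f(G)=\E_\Gamma f(G\cup\Gamma)$. Unless stated otherwise, $G\sim G(n,\pi)$ in this section. Let $\tau=\lceil D\log n\rceil$ and $\ell=4\tau^2=O(\log^4n)$.

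The variance recursion in the following proof is due to Kothari and Lin \cite[\S1.2]{KL26}, who use it with two-sided noise.

\begin{lemma}[Smoothing]\label{lem:smooth}
We can write $\bar A=\sum_iF_i^2+\Delta$, where the $F_i$ are symmetric-matrix-valued polynomials of degree at most $\ell$ in the edges, $\sum_i\|F_i\|^2\le2R$, and $\E\|\Delta\|_{\rm tr}\le4Rn^{-2D}$.
\end{lemma}

\begin{proof}
Let $p_j=p\,2^{-j/\tau}$ for $0\le j\le\tau$. Let $\mathsf T_jf(G)=\E f(G\cup\Gamma_j)$, where adding $\Gamma_j$ raises the density from $p_j$ to $p_{j-1}$. Then $\bar A=\mathsf T_\tau\cdots\mathsf T_1A$. The operator $\mathsf T_j$ sends the $p_{j-1}$-biased character of an edge set $H$ to $\rho_j^{|H|}$ times the $p_j$-biased one, where
\[
\rho_j^2=\frac{p_j(1-p_{j-1})}{p_{j-1}(1-p_j)}\le2^{-1/\tau}.
\]
Define $Q_0=A$, $\Phi_j=\mathsf T_j(Q_{j-1}^{1/2})$ and $Q_j=\mathsf T_jQ_{j-1}-\Phi_j^2$. So $Q_j(G)$ is the variance of a random matrix. If $0\preceq Y\preceq aI$, then
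\[
0\preceq\E Y^2-(\E Y)^2\preceq\E(Y-\tfrac a2I)^2\preceq\tfrac{a^2}4I .
\]
Hence $0\preceq Q_j\preceq4^{-j}I$. Unrolling the recursion gives
\[
\bar A=\sum_{j=1}^\tau\mathsf T_\tau\cdots\mathsf T_{j+1}(\Phi_j^2)+Q_\tau .
\]
Let $\Psi_j$ be the part of $\Phi_j$ of degree at most $\ell$. Under $G(n,p_j)$ we have
\[
\|\Psi_j\|^2\le\|\Phi_j\|^2\le R4^{1-j},\qquad \|\Phi_j-\Psi_j\|^2\le2^{-\ell/\tau}R4^{1-j}.
\]
By Cauchy--Schwarz, $\E\|\Phi_j^2-\Psi_j^2\|_{\rm tr}\le2R4^{1-j}4^{-\tau}$. Replacing each $\Phi_j$ by $\Psi_j$ and dropping $Q_\tau$ thus costs at most $4R4^{-\tau}\le4Rn^{-2D}$ in expected trace norm. What remains of the $j$th term is an average of squares of restrictions $\Psi_j(\,\cdot\cup\Gamma')$. These have degree at most $\ell$ and average squared norm $\|\Psi_j\|^2$.
\end{proof}

\subsection{The Pseudo-density}

Let $\chi_H=\prod_{e\in H}(G_e-\pi)/\sqrt{\pi(1-\pi)}$ and $\kappa=\sqrt{(1-\pi)/\pi}\ge1$. Then $|\chi_H|\le\kappa^{|H|}$, and $\chi_H=\kappa^{|H|}$ when all edges of $H$ are present. For a vertex set $S$, let $E_S$ be the set of pairs in $S$ that do not lie inside $C_0$. Let $v(H)$ be the number of endpoints of $H$ outside $C_0$. Following \cite{BHKKMP}, define
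\[
\mu_y=\sum_{H\subseteq E_y,\ v(H)\le D}\kappa^{|H|}\chi_H,\qquad \cL(f)=\E_y\E_G\,\mu_y(G)f(G,y).
\]
Put $b=n^{\eps/10}$, $\tilde k=kb$ and $\tilde\sigma=2\ell\sigma$. By \eqref{eq:par}, $\tilde k\tilde\sigma\le\Lambda^{-2}$.

Let $T$ be a set of $a\le2D$ vertices outside $C_0$. Since $1+\kappa^2=1/\pi$ and $|E_{T\cup C_0}|\le\binom a2+ad\le2aD$,
\begin{equation}\label{eq:weights}
\sum_{H\subseteq E_{T\cup C_0}}\kappa^{2|H|}\le\pi^{-2aD}\le b^a,
\qquad\text{and so}\qquad
\sum_{H\subseteq E_y,\ v(H)=a}\kappa^{2|H|}\le\tilde k^a .
\end{equation}
In particular $|\mu_y|\le2\tilde k^D$ everywhere.

The next three lemmas evaluate $\cL$ on the terms of \eqref{eq:factor} after smoothing.

\begin{lemma}[Positivity]\label{lem:pos}
$\cL(\tr(\bar AB))\ge-3n^{-5d}$.
\end{lemma}

\begin{proof}
Let $F$ be one of the polynomials in Lemma~\ref{lem:smooth}, and let $Z=n^{4d}\|F\|^2$. Put $h=FB(y)^{1/2}$, so that $\tr(F^2B)=\|h\|_F^2$ and $\|h\|^2\le Z$. Expand $h=\sum_{H\subseteq E_y}h_H\chi_H$, where $h_H$ depends only on edges outside $E_y$.

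A Fourier set of $F$ has at most $2\ell$ endpoints. By spreadness, $y\setminus C_0$ contains $a$ of them with probability at most $\tilde\sigma^a$. Therefore
\begin{equation}\label{eq:tail}
\E_y\sum_{v(H)\ge a}\|h_H\|^2\le Z\tilde\sigma^a .
\end{equation}
Let $h'$ be the part of $h$ with $v(H)\le2D$. By the bound on $|\mu_y|$, Cauchy--Schwarz and \eqref{eq:tail}, replacing $h$ by $h'$ changes $\cL(\|h\|_F^2)$ by at most $4\tilde k^DZ\tilde\sigma^D\le4Z\Lambda^{-2D}$.

For $h'$ we have
\[
\E_G\mu_y\|h'\|_F^2=\sum_{H,H'}\langle h_H,h_{H'}\rangle\,\E_G[\mu_y\chi_H\chi_{H'}].
\]
Because $\chi_e^2=1+(\kappa-1/\kappa)\chi_e$, the product $\chi_H\chi_{H'}$ has nonnegative Fourier coefficients. Pairing it with $\mu_y$ discards the characters with $v>D$ and evaluates the rest at the complete graph. Hence
\[
0\le\E_G[\mu_y\chi_H\chi_{H'}]\le\kappa^{|H|+|H'|},
\]
with equality on the right if $v(H)+v(H')\le D$. If equality held for all pairs, the sum would be $\|\sum_H\kappa^{|H|}h_H\|^2\ge0$. Thus
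\[
\E_G\mu_y\|h'\|_F^2\ \ge\ -\sum_{\substack{a,a'\le2D\\ a+a'>D}}s_as_{a'},\qquad\text{where } s_a=\sum_{v(H)=a}\kappa^{|H|}\|h_H\| .
\]
By \eqref{eq:weights} and \eqref{eq:tail}, $\E_ys_a^2\le Z(\tilde k\tilde\sigma)^a\le Z\Lambda^{-2a}$. Altogether
\[
\cL(\tr(F^2B))\ge-Z\big(4\Lambda^{-2D}+(2D+1)^2\Lambda^{-D-1}\big)\ge-Z\Lambda^{-D}.
\]
Summing over the $F_i$ gives at least $-2n^{7d}\Lambda^{-D}$. The term $\Delta$ contributes at most $2\tilde k^Dn^{4d}\cdot4Rn^{-2D}\le n^{7d}\Lambda^{-D}$ in absolute value. Now apply \eqref{eq:par}.
\end{proof}

\begin{lemma}[Clique constraints]\label{lem:dead}
For each small set $C$, $\big|\cL\big(\gamma_C\cdot\overline{\mathbf 1_{\cR}\miss_C}\big)\big|\le r\Lambda^{d-D}$.
\end{lemma}

\begin{proof}
Let $f=\overline{\mathbf 1_{\cR}\miss_C}$. It takes values in $[0,1]$. It vanishes whenever $E_C\subseteq G$, because the noise only adds edges.

Only transversals $y\supseteq C$ contribute. For these, consider the terms of $\mu_y$ in which $H$ has at most $D-d$ endpoints outside $C_0\cup C$. This condition implies $v(H)\le D$ and does not depend on $H\cap E_C$. So the sum of these terms is a multiple of $\prod_{e\in E_C}(1+\kappa\chi_e)=\prod_{e\in E_C}G_e/\pi$, and its product with $f$ is zero.

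All other terms have $v(H)=a$ for some $D-d<a\le D$. By spreadness, $\E_y\sum_{H\subseteq E_y,\,v(H)=a}\hat f(H)^2\le\sigma^a$. By \eqref{eq:weights} and Cauchy--Schwarz, level $a$ contributes at most $r(\tilde k\sigma)^{a/2}\le r\Lambda^{-a}$. Sum over $a$.
\end{proof}

\begin{lemma}[Normalization]\label{lem:norm}
$\cL(\overline{\mathbf 1_{\cR}})\ge\beta/2$.
\end{lemma}

\begin{proof}
Write $\E_y\mu_y=1+\sum_{a=1}^Du_a$ with $u_a=\sum_{|T|=a}c_T\varphi_T$. Here $T$ is disjoint from $C_0$, $c_T=\Pr[T\subseteq y]$, and $\varphi_T$ is the sum of $\kappa^{|H|}\chi_H$ over those $H\subseteq E_{T\cup C_0}$ that touch every vertex of $T$. We have $|\varphi_T|\le b^a$ by \eqref{eq:weights}, and $\sum_Tc_T^2\le(k\sigma)^a$.

Let $s$ be the least even integer above $3d\log n$. The expectation of $\varphi_{T_1}\cdots\varphi_{T_s}$ is zero if some vertex lies in exactly one $T_i$. Otherwise it is at most $b^{as}$. Let $\xi_v$ be independent variables equal to $2$ with probability $1/3$ and to $-1$ otherwise. They have mean zero, variance $2$, and all higher moments at least $1$. Comparing term by term and using Fact~\ref{fact:hyper},
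\[
\|u_a\|_s\le b^a\Big\|\sum_Tc_T\prod_{v\in T}\xi_v\Big\|_s\le\big(b\sqrt{6sk\sigma}\big)^a .
\]
So $\|\E_y\mu_y-1\|_s\le1/4$ by \eqref{eq:par}. The function $\overline{\mathbf 1_{\cR}}$ takes values in $[0,1]$ and has mean $\beta\ge2^{-s}$. H\"older's inequality gives $\cL(\overline{\mathbf 1_{\cR}})\ge\beta-\beta^{1-1/s}/4\ge\beta/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plant} for semidefinite gates]
Average \eqref{eq:factor} over $\Gamma$ and apply $\cL$. Lemmas~\ref{lem:pos}--\ref{lem:norm} give
\[
\frac{\beta}{2r}\le3n^{-5d}+n^dr\Lambda^{d-D}\le4n^{-5d}.
\]
Hence $\beta\le8n^{-4d}<n^{-3d}$, a contradiction.
\end{proof}

\section{Planting for Span Gates}

Let $\F$ be the field of the gate, and let $i(j)$ be the input that labels its $j$th vector. For $y\in\cY$, write the target as a combination of available vectors with coefficients $b_j(y)$. For $G\in\cR$, take a linear functional that is $1$ on the target and $0$ on the vectors available for $G\cup K_{C_0}$. Let $a_j(G)$ be its value on the $j$th vector. Then $\sum_ja_j(G)b_j(y)=1$.

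If the $j$th summand is nonzero, then $z_{i(j)}$ is $1$ on $K_y$ and $0$ on $G\cup K_{C_0}$. So the term $C_{i(j)}(y)$ is missing, and
\begin{equation}\label{eq:span}
1=\sum_{j\le r:\ b_j(y)\ne0}a_j(G)\,b_j(y)\,\miss_{C_{i(j)}(y)}(G)\qquad(G\in\cR,\ y\in\cY).
\end{equation}
We will multiply \eqref{eq:span} by suitable functions and estimate the dimension of their span in two ways.

\subsection{Labels and Local Designs}

Let $q=\lceil n^{\eps/8}\rceil$ and $Q=\{0,1,\dots,q\}$. Let
\[
X=\{x\in Q^w:\ \text{exactly one coordinate of $x$ is }0\}.
\]
We call that coordinate the \emph{hole} of $x$.

There are $k'=k-|C_0|$ parts that do not meet $C_0$. Split each into $M$ \emph{blocks} of $w$ vertices, and let $\Omega=X^{k'M}$. A point $\zeta\in\Omega$ gives each block a word in $X$, and so gives each vertex of a block a label in $Q$. The remaining vertices outside $C_0$ get the label $0$.

Draw a \emph{host graph} of density $p$ on $C_0\cup(([n]\setminus C_0)\times Q)$. Call $\{v\}\times Q$ the \emph{fiber} of $v$. Each $\zeta$ selects one host vertex from each fiber, and thereby induces a graph $G_\zeta$ on $[n]$ that is distributed as $G(n,p)$. So the set $\cB=\{\zeta:G_\zeta\in\cR\}$ has expected density $\beta$ in $\Omega$.

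By \eqref{eq:par}, $qp^{3D}\ge n^{\eps/20}$. A union bound shows that, except with probability $n^{O(D)}\exp(-n^{\eps/20})<\beta/2$, the host graph has the following property:
\begin{quote}
every fiber contains a common neighbor of any $3D$ or fewer host vertices outside it.
\end{quote}
Fix a host graph with this property for which $\cB$ has density at least $\beta/2>n^{-4d}$.

The \emph{marginal} of a function $\nu:\prod_iU_i\to\F$ on a set $I$ of coordinates is obtained by summing out the other coordinates. The next lemma is proved in Appendix~\ref{app:design}.

\begin{lemma}[Local designs]\label{lem:design}
Let $U_1,\dots,U_{k'}$ be disjoint vertex sets in a graph. Suppose that each $U_i$ contains a common neighbor of any $2D$ or fewer vertices from the other sets. Then there is $\nu:\prod_iU_i\to\F$ with total sum $1$ whose marginals on at most $D$ coordinates are supported on cliques.
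\end{lemma}

For $y\in\cY$, apply the lemma to the fibers of $y\setminus C_0$, each restricted to the common neighbors of $C_0$. Extend the result by zero to $\nu_y:Q^{k'}\to\F$.

Let $\zeta_y\in Q^{k'}$ be the labels of $y\setminus C_0$. For a small set $C\subseteq y$, the value $\miss_C(G_\zeta)$ depends on at most $d$ coordinates of $\zeta_y$. Regard it as a function on $Q^{k'}$. It vanishes on the support of every marginal of $\nu_y$ on at most $D$ coordinates that include those it depends on. Therefore
\begin{equation}\label{eq:marg}
\text{all marginals of $\nu_y\cdot\miss_C$ on at most $D-d$ coordinates are zero.}
\end{equation}

\subsection{The Hole Gadget}

For $x\in X$ and $1\le a\le q$, let $\lin_a(x)$ be the set of $x'\in X$ such that filling the holes of $x$ and $x'$ with $a$ gives the same word. Let $L\subseteq\F^X$ be spanned by the indicators of all lines. For fixed $a$ the lines partition $X$, so $1\in L$. There are at most $q^{w+1}$ lines, while $|X|=wq^{w-1}$. So $\dim L\le\lambda|X|$ with $\lambda=q^2/w$, and
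\begin{equation}\label{eq:lambda}
k\lambda\le2n^{-3\eps/4}\le1/(2\Lambda).
\end{equation}

Let $u$ be the hole of $x$. Every $x'\in\lin_a(x)$ other than $x$ has $x'_u=a$. Writing $\delta_x$ for the indicator of $x$, define
\[
\psi_x=\delta_x-\sum_{a=1}^q\mathbf 1_{\lin_a(x)\setminus\{x\}}.
\]
As functions of $x'$, the product $\psi_x\mathbf 1[x'_u=0]$ equals $\delta_x$, and $\psi_x\mathbf 1[x'_u=a]$ equals $\delta_x-\mathbf 1_{\lin_a(x)}$ for $a\ge1$. This gives the key property of the gadget:
\begin{equation}\label{eq:gadget}
\psi_x(x')\,\mathbf 1[x'_u=a]\ \in\ \delta_x+L\qquad\text{for every }a\in Q .
\end{equation}

A \emph{lift} $\hat y$ chooses, in each of the $k'$ parts, a block $j_i$ and a word $x_i\in X$. There are $N=(M|X|)^{k'}$ lifts. The holes of the $x_i$, together with $C_0$, form a transversal $y$. Let $\hat\cY$ be the set of lifts with $y\in\cY$.

By condition 3, $|\hat\cY|\ge n^{-d}N$. Viewed as a family of sets of (block, word) pairs, $\hat\cY$ is $\hat\sigma$-spread by condition 2, where
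\[
\hat\sigma=\frac{\sigma w}{|X|}=\frac{\Lambda}{M|X|}.
\]
For $\hat y\in\hat\cY$ define $F_{\hat y}:\Omega\to\F$ by
\[
F_{\hat y}(\zeta)=\nu_y(\zeta_y)\prod_{i=1}^{k'}\psi_{x_i}(\zeta^{j_i}),
\]
where $\zeta^j$ is the word of $\zeta$ in block $j$. Let $\mathcal V$ be the span of the restrictions of these functions to $\cB$.

\subsection{The Span Is Small}

\begin{lemma}\label{lem:small}
$\dim\mathcal V\le n^{-10d}N$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be spanned by the products $\prod_if_i(\zeta^{j_i})$, over all choices of one block per part, in which at least $D-d$ of the factors $f_i\in\F^X$ lie in $L$. By \eqref{eq:lambda},
\[
\dim\mathcal H\le M^{k'}\binom{k'}{D-d}\lambda^{D-d}|X|^{k'}\le\Lambda^{d-D}N .
\]
Expand $\nu_y\cdot\miss_C$ in the tensor basis of $\F^{Q^{k'}}$ built from $\delta_0$ and the differences $\delta_a-\delta_0$. The coefficient of a basis element that uses differences exactly on $I$ is a value of the marginal on $I$. By \eqref{eq:marg}, only elements with more than $D-d$ differences occur. By \eqref{eq:gadget}, $\psi_{x_i}$ times a difference lies in $L$. Hence $F_{\hat y}\cdot\miss_C\in\mathcal H$ for every small $C\subseteq y$.

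Now multiply \eqref{eq:span}, with $G=G_\zeta$, by $F_{\hat y}$. On $\cB$ this places $F_{\hat y}$ in $\sum_{j\le r}a_j\mathcal H$. That space does not depend on $\hat y$, and it has dimension at most $r\Lambda^{d-D}N\le n^{-10d}N$.
\end{proof}

\subsection{The Span Is Large}

\begin{lemma}\label{lem:large}
$\dim\mathcal V\ge n^{-d}N/4$.
\end{lemma}

\begin{proof}
Choose an ordered basis of $\F^X$ that starts with $1$, continues with the rest of a basis of $L$, and ends with point indicators $\delta_x$. Call those points $x$ \emph{good}. At most $\lambda|X|$ points are not good.

A \emph{monomial} is a product of one basis element for each block. The monomials form a basis of $\F^\Omega$, which we order lexicographically. Call a monomial \emph{standard} if, on $\cB$, it is not a linear combination of smaller ones. Exactly $|\cB|$ monomials are standard, so their density exceeds $n^{-4d}$.

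We use the following closure property, which is familiar from order shattering \cite{ARS02}: replacing some factors of a standard monomial by $1$ gives a standard monomial. To see this, suppose that $e=e'f$, where $f$ consists of the replaced factors, and that $e'$ is on $\cB$ a combination of monomials $e''<e'$. Consider the first block where $e''$ and $e'$ differ. It is not a replaced block, since $1$ is the smallest basis element. So $e''f$ agrees with $e$ before this block and is smaller in it. Hence $e''f$ expands into monomials smaller than $e$, and $e$ is not standard.

Call $\hat y\in\hat\cY$ good if all its words are good. By spreadness, the fraction of lifts that are not good is at most $k'M\cdot\lambda|X|\cdot\hat\sigma\le k\lambda\Lambda\le1/2$. For good $\hat y$, let $e_{\hat y}=\prod_i\delta_{x_i}(\zeta^{j_i})$. These monomials are distinct. By \eqref{eq:gadget} and $\sum\nu_y=1$,
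\begin{equation}\label{eq:lead}
F_{\hat y}=e_{\hat y}+(\text{smaller monomials}).
\end{equation}

Let $\mathcal Z$ be the set of good lifts for which $e_{\hat y}$ is not standard. We claim that $|\mathcal Z|<|\hat\cY|/4$. If not, $\mathcal Z$ is $4\hat\sigma$-spread. Select each (block, basis element) pair independently with probability $1/|X|$. Since $M/\Lambda\ge n^{\eps/2}/2$, we have $1/|X|\ge4c_0\hat\sigma\log(kn^{4d})$. By Fact~\ref{fact:spread}, with probability at least $1-n^{-4d}$ we select all the factors $\delta_{x_i}$ of some member of $\mathcal Z$.

This probability does not decrease if, one block at a time, we switch to selecting exactly one uniformly random basis element. Indeed, each member uses at most one element of a given block. So with the other blocks fixed, the event either holds already or requires hitting some set $T$, and $|T|/|X|\ge1-(1-1/|X|)^{|T|}$.

Thus at least a $1-n^{-4d}$ fraction of all monomials can be turned into some $e_{\hat y}$ with $\hat y\in\mathcal Z$ by replacing factors by $1$. One of these monomials is standard. This contradicts the closure property and proves the claim.

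So at least $|\hat\cY|/4$ lifts are good and have $e_{\hat y}$ standard. The corresponding $F_{\hat y}$ are linearly independent on $\cB$. Otherwise, by \eqref{eq:lead}, the largest $e_{\hat y}$ in a dependence would be a combination of smaller monomials.
\end{proof}

Lemmas~\ref{lem:small} and~\ref{lem:large} contradict each other. This proves Lemma~\ref{lem:plant} for span gates and completes the proof of Theorem~\ref{thm:main}.

\appendix
\section{Omitted Proofs}

\subsection{Factorization: Proof of Lemma~\ref{lem:factor}}\label{app:factor}

For $u\in\Acc$ and $v\in\Rej$ let $W_0(u,v)=\sum_iu_i(1-v_i)-1/r$. We first show that $W_0$ has PSD rank at most $3r+2$. Passing to the dual gate transposes $W_0$, so it suffices to treat a primal gate.

Choose $x=x^u\in P$ with $\sum_ix_i(1-u_i)\le\theta$. The affine function $\phi_v(x)=\sum_ix_i(1-v_i)-\theta-1/r$ is nonnegative on $P$, and
\[
W_0(u,v)=\phi_v(x)+\Big(\theta-\sum_ix_i(1-u_i)\Big)+\sum_i\big((1-x_i)u_i(1-v_i)+x_i(1-u_i)v_i\big).
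\]
The first term has PSD rank at most $r+1$ by Fact~\ref{fact:psd}(a). The rest is a sum of $2t+1$ nonnegative matrices of rank at most one.

Now take $y\in\cY$ and $G\in\cR$, and put $u=z(K_y)$ and $v=z(G\cup K_{C_0})$. Then
\[
\sum_C\gamma_C(y)\miss_C(G)-\frac1r=W_0(u,v)+\sum_i\ \sum_{C\text{ a term of }z_i}\mathbf 1[C_i(y)=C]\,\big(v_i-1+\miss_C(G)\big).
\]
Each summand on the right is a nonnegative function of $y$ times a nonnegative function of $G$. So the left side has PSD rank at most $3r+2+rn^d\le n^{3d}$, and its entries are at most $r$. Apply Fact~\ref{fact:psd}(b), and set $A(G)=0$ for $G\notin\cR$. \qed

\subsection{Local Designs: Proof of Lemma~\ref{lem:design}}\label{app:design}

We need a partite version of the connectivity criteria of Meshulam \cite{Mes01} and Kahle \cite{Kah09}. Homology is reduced, with coefficients in $\F$.

\begin{lemma}\label{lem:acyclic}
Let $U_1,\dots,U_t$ be disjoint vertex sets, each containing a common neighbor of any $2t-2$ or fewer vertices from the others. Let $\Sigma$ be the complex of cliques with at most one vertex in each $U_i$. Then $\tilde H_j(\Sigma)=0$ for $j\le t-2$.
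\end{lemma}

\begin{proof}
For $t=1$ this says that $U_1$ is nonempty. For $t\ge2$, fix $u\in U_1$ and start from the subcomplex induced on $u$ and its neighbors in $U_2,\dots,U_t$. This is a cone. Add the remaining vertices one at a time, beginning with those of $U_1$.

When $v\in U_i$ is added, its link is a complex of the same kind on $t-1$ sets $U'_j\subseteq U_j$, for $j\ne i$. If $j\ne1$, then $U'_j$ contains all common neighbors of $u$ and $v$ in $U_j$. If $j=1$, it contains all neighbors of $v$ in $U_1$. So the link satisfies the hypothesis for $t-1$, and by induction its homology vanishes up to dimension $t-3$. By Mayer--Vietoris, attaching a cone over the link keeps $\tilde H_j=0$ for $j\le t-2$.
\end{proof}

For $|I|\le D$ we construct functions $\nu_I$ on $\prod_{i\in I}U_i$, supported on cliques, such that the marginal of $\nu_I$ on each $J\subseteq I$ is $\nu_J$. Start with $\nu_\emptyset=1$.

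Let $I=\{i_1<\dots<i_t\}$, and suppose that $\nu_J$ has been defined for all $J\subsetneq I$. Orient simplices by the order of the sets $U_i$, and regard each $\nu_J$ as a chain. By consistency, $\sum_s(-1)^{s-1}\nu_{I\setminus i_s}$ is a cycle of dimension $t-2$ in the complex on $(U_i)_{i\in I}$. By Lemma~\ref{lem:acyclic} it is the boundary of a chain $\nu_I$. Comparing the faces that omit $U_{i_s}$ shows that $\nu_I$ has marginal $\nu_{I\setminus i_s}$, as required.

Finally, fix a vertex $o_i\in U_i$ for each $i$, and set
\[
\nu=\sum_{|I|\le D}\ \sum_{J\subseteq I}(-1)^{|I\setminus J|}\ \nu_J\otimes\bigotimes_{i\notin J}\delta_{o_i}.
\]
Summing out any coordinate of $I$ cancels the inner sum. So for $|I_0|\le D$, only the sets $I\subseteq I_0$ contribute to the marginal of $\nu$ on $I_0$. By M\"obius inversion this marginal is $\nu_{I_0}$. The case $I_0=\emptyset$ gives total sum $1$. \qed

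\end{document}
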